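\documentclass[a4paper,11pt,DIV=12]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}\newcommand{\fq}{\mathfrak q}
\newcommand{\fZ}{\mathfrak Z}\newcommand{\bg}{\mathbf g}
\newcommand{\be}{\mathbf e}\newcommand{\lf}{\mathrm{lf}}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Ind}{Ind}
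\DeclareMathOperator{\im}{im}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\cyc}{cyc}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}

\title{The Rubin--Stark Conjecture for multiquadratic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Rubin--Stark Conjecture, and the associated annihilation of ray
class groups, for every multiquadratic extension of number fields. There is no
condition on the base field, the ramification, the order of vanishing or the
size of the set $S$. We also complete the proof of a conjecture of
Burns--Kurihara--Sano for biquadratic extensions. The necessary congruences come
from a fixed point formula in $K$-homology for $S$-arithmetic subgroups of
$\PGL_2$.
\end{abstract}

\section{Introduction and statement of main results}

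For an extension of number fields whose Galois group has exponent two, the
rational form of Stark's Conjecture follows from the analytic class number
formula. The integral refinements of Stark \cite{St80} and Rubin \cite{Ru96} lie
deeper, because they predict congruences modulo powers of $2$ between the class
numbers and units of \emph{different} quadratic extensions of the base field.
Over a general base field these have been known only under extra hypotheses,
typically that many Euler factors have been removed. In this article we prove
them in all cases.

Let $K/k$ be a finite abelian extension of number fields with group $G$. A
`Rubin datum' for $K/k$ is a triple $(S,V,T)$ of finite sets of places of $k$
such that
\begin{enumerate}[label=(H\arabic*)]
\item $S$ contains the set $S_\infty$ of infinite places and all ramified places,
\item $V\subsetneq S$, and every place in $V$ splits completely in $K$,
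\item $T\cap S=\emptyset$, and the group $\cO_{K,S,T}^\times$ of $S$-units of $K$
congruent to $1$ at all places above $T$ is torsion free.
\end{enumerate}
Put $r=|V|$. With $L_{S,T}(\chi,s)$ the $S$-truncated, $T$-modified $L$-series
of $\chi\in\widehat G$ and $e_\chi$ the idempotent of $\chi$, set
\[
\theta^{(r)}_{S,T}=\sum_{\chi\in\widehat G}
\big(\lim_{s\to0}s^{-r}L_{S,T}(\chi^{-1},s)\big)e_\chi .
\]
Write $X_{K,S}$ for the group of formal sums of places of $K$ above $S$ with
coefficient sum zero, and
$\rho\colon\R\otimes\cO_{K,S}^\times\to\R\otimes X_{K,S}$ for the isomorphism
$a\mapsto-\sum_w\log|a|_w\,w$. The Rubin--Stark Conjecture
\cite[Conj.~B$'$]{Ru96} asserts that
\[
I^V_{S,T}=\big\{\theta^{(r)}_{S,T}\cdot{\det}_{\R[G]}(f_\R\circ\rho^{-1})
\ \big|\ f\in\Hom_{\Z[G]}(\cO_{K,S,T}^\times,X_{K,S})\big\}
\]
is contained in $\Z[G]$. Let $\Cl_{K,S,T}$ be the ray class group of $\cO_{K,S}$
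modulo $T$. We call $K/k$ multiquadratic if $G\cong(\Z/2\Z)^m$ for some $m$.

\begin{thm}\label{main}
Let $K/k$ be a multiquadratic extension of number fields. For every Rubin datum
$(S,V,T)$ one has
\[
I^V_{S,T}\subseteq\Ann_{\Z[G]}(\Cl_{K,S,T}).
\]
In particular, the Rubin--Stark Conjecture holds for $K/k$. If $|S|\ge|V|+2$,
then $I^V_{S,T}$ even annihilates $\Cl_{K,V\cup S_\infty,T}$.
\end{thm}

The closest earlier result is the annihilation theorem of Bullach and Mac\'ias
Castillo \cite{BM23} for $p$-elementary extensions. For $p=2$, where it recovers
work of Sands \cite{Sa04,Sa12} and Mac\'ias Castillo \cite{Ma12}, it gives the
displayed inclusion provided that
\[
|S|\ge\max\{|V|+2,\ |V|+m+2-\dim_{\mathbb F_2}(\Cl_{k,S,T}/2)\}.
\]
Theorem \ref{main} removes this hypothesis altogether.

Burns, Kurihara, and Sano \cite{BKS16} define a `transpose Selmer group'
$\Sel^{\rm tr}_{K,S,T}$, an extension of $X_{K,S}$ by $\Cl_{K,S,T}$. They
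conjecture (Conj.~7.3 and Lem.~2.8 of \emph{loc.~cit.}) that
\begin{equation}\label{bks}
I^V_{S,T}=\Fitt^{r}_{\Z[G]}(\Sel^{\rm tr}_{K,S,T}).
\end{equation}
This would follow from the equivariant Tamagawa Number Conjecture at $s=0$. For
biquadratic extensions \eqref{bks} is proved in \cite{BM23} when $|S|\ge|V|+2$.
The case left open there amounts to a question on the sign of a regulator (see
also \cite{Bu14}), which our second result settles.

\begin{thm}\label{second}
Let $K/k$ be a multiquadratic extension of number fields.
\begin{enumerate}[label=(\roman*)]
\item If some place of $k$ has decomposition group $G$ and no other place,
finite or infinite, ramifies in $K$, then the equivariant Tamagawa Number
Conjecture at $s=0$ holds for $K/k$.
\item If $K/k$ is biquadratic, then \eqref{bks} holds for every Rubin datum.
\end{enumerate}
\end{thm}

To prove Theorem \ref{main} we first reduce, in \S\,\ref{sec2}, to a congruence
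between determinants of Kummer cocycles, one for each quadratic character. The
units and class group attached to such a character describe the fixed locus of
an involution in $\PGL_2(k)$ on a product of hyperbolic spaces and trees. In
\S\,\ref{sec3} we construct $K$-homology classes on the factors of this product.
In \S\,\ref{sec4} we show that the integrality of the index of their product is
the required congruence.

\begin{rk}
\begin{enumerate}[label=(\alph*)]
\item Torsion in arithmetic groups has long been used to obtain congruences for
class numbers, for example by Pizer \cite{Pi76} and Brown \cite{Br74}. The main
additional ingredient here is Lemma \ref{aux}, which makes Kummer cocycles of
units appear in a fixed point formula.
\item We prove nothing new about $p$-elementary extensions for odd $p$, and we
do not prove \eqref{bks} in general when $m\ge3$.
\end{enumerate}
\end{rk}

By \cite[Prop.~2.5]{Ru96}, the case $r=1$ of Theorem \ref{main} has the following
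consequence.

\begin{cor}
Stark's rank one abelian conjecture \cite[Ch.~IV, \S\,2]{Ta84}, including the
assertion that the $|\mu_K|$-th root of the Stark unit generates an abelian
extension of $k$, holds for all multiquadratic extensions $K/k$ of number fields.
\end{cor}

\section{Rubin--Stark elements}\label{sec2}

Put $\Sigma=S\setminus V$ and $d=|\Sigma|$. Choose places $w_1,\dots,w_r$ of $K$
above the places in $V$, and a place $w_0$ above $\Sigma$. The Rubin--Stark
element $\varepsilon^V_{S,T}\in\R\otimes\bigwedge^r_{\Z[G]}\cO_{K,S}^\times$ is
the preimage of $\theta^{(r)}_{S,T}\bigwedge_{j}(w_j-w_0)$ under
$\bigwedge^r\rho$. We write $\varepsilon^V_S$ for its analogue with
$T=\emptyset$. By \cite[Lem.~2.2]{Ma12},
\[
I^V_{S,T}=\big\{\Phi(\varepsilon^V_{S,T})\ \big|\
\Phi\in\textstyle\bigwedge^r_{\Z[G]}\Hom_{\Z[G]}(\cO^\times_{K,S,T},\Z[G])\big\}.
\]

\begin{rk}
The following earlier cases of the Rubin--Stark Conjecture overlap with Theorem
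\ref{main}. Longer lists are given in \cite[\S\,2]{BM23} and
\cite[\S\,3.3]{EF26}.
\begin{enumerate}[label=(\alph*)]
\item Quadratic extensions \cite[Thm.~3.5]{Ru96}.
\item Fields $K$ abelian over $\Q$ \cite{BG03,Fl11}, and many abelian extensions
of imaginary quadratic fields \cite{BH21}.
\item CM extensions of totally real fields; see \cite{DK23}, and \cite{DKSW} for
the prime $2$.
\item For multiquadratic extensions and $r=1$, Dummit, Sands, and Tangedal
\cite{DST03} proved that the Stark unit exists. They proved the abelian
condition for biquadratic extensions and in many further cases.
\end{enumerate}
\end{rk}

From now on $K/k$ is multiquadratic of degree $2^m$, and $\Lambda=\Z_2[G]$. A
finite place is `dyadic' if it divides $2$, and `odd' otherwise.

\subsection{A first reduction}

\begin{lem}\label{lambda}
For every prime $\ell$ there is an element
$\lambda^{(\ell)}_K\in\Q_\ell[G]^\times$ whose class modulo $\Z_\ell[G]^\times$
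depends only on $K/k$ and is compatible with passage to quotients of $G$, such
that $\chi(\lambda_K^{(\ell)})\in\Z_\ell^\times$ for all $\chi\in\widehat G$ and
\[
\Z_\ell\cdot I^V_{S,T}
=\lambda^{(\ell)}_K\cdot\Z_\ell\cdot\Fitt^r_{\Z[G]}(\Sel^{\rm tr}_{K,S,T})
\]
for every Rubin datum. The equivariant Tamagawa Number Conjecture at $s=0$ holds
for $K/k$ if and only if $\lambda^{(\ell)}_K\in\Z_\ell[G]^\times$ for all $\ell$.
\end{lem}

\begin{proof}
Take the coordinate of the zeta element of \cite[Def.~3.5]{BKS16} with respect
to a $\Z_\ell[G]$-basis of the determinant of the Weil-\'etale complex. Its
functorial properties and the last claim are in \cite[\S\,3]{BKS16}. The
displayed equality follows from Thm.~5.14 and the proof of Thm.~7.5 there.
Rationality and the claim on $\chi(\lambda^{(\ell)}_K)$ follow from the class
number formula for $k$ and its quadratic extensions. See \cite[\S\,3]{BM23} for
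an account in this form.
\end{proof}

Thus \eqref{bks} holds away from $2$. Put $\lambda_K=\lambda_K^{(2)}$. Since
$X_{K,S}\cong X_{K,\Sigma}\oplus\Z[G]^r$, we have
$\Fitt^r(\Sel^{\rm tr}_{K,S,T})\subseteq\Fitt^0(X_{K,\Sigma})$, with equality if
$\Cl_{K,S,T}=0$. The Rubin--Stark Conjecture for $K/k$ therefore follows from
the next statement, whose proof will be completed in \S\,\ref{eval}.

\begin{thm}\label{core}
Let $\Sigma$ be a non-empty finite set of places of $k$ containing all places,
finite or infinite, that ramify in $K$. Then
$\lambda_K\Fitt^0_{\Z[G]}(X_{K,\Sigma})\subseteq\Lambda$.
\end{thm}

\begin{lem}\label{reduce}
It suffices to prove Theorem \ref{core} when $G$ is generated by the
decomposition groups of the places in $\Sigma$.
\end{lem}

\begin{proof}
We use induction on $m$. Suppose these groups lie in a subgroup $H$ of index
two, and choose a $G$-map from the set of places above $\Sigma$ to $G/H$. Summing
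coefficients over the fibre of $H$ gives a surjection $X_{K,\Sigma}\to\Z$, where
$G$ acts on $\Z$ by the character with kernel $H$. Call its kernel $X'$, and fix
a place $w$ in this fibre. Choose a free module $F=F'\oplus\Z[G]$ of finite rank
$n$ and a surjection $F\to X_{K,\Sigma}$ that maps $F'$ onto $X'$ and $(0,1)$ to
a lift of $1$. For $g\notin H$ let $t_g\in F'\times\{1\}$ lift $w-gw$. Then
$(1+g)t_g$ is a relation. The annihilator of $\Z$ is generated by the elements
$1+g$ with $g\notin H$. Hence the module of relations is generated by the
$(1+g)t_g$ and by relations lying in $F'$.

It follows that $\Fitt^0(X_{K,\Sigma})$ is generated by elements $(1+g)y$, where
$y=\det(t_g,y_2,\dots,y_n)$ and the $y_j$ are relations. Let $K'$ be the fixed
field of $g$. Both $t_g$ and the $y_j$ map to zero under the surjection
$F\to X_{K',\Sigma}$, so the image of $y$ lies in $\Fitt^0(X_{K',\Sigma})$. By
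induction $\lambda_Ky$ has integral image in $\Q_2[G/\langle g\rangle]$. This
means that $(1+g)\lambda_Ky\in\Lambda$.
\end{proof}

We assume from now on that $G$ is generated by these decomposition groups and
that $G\ne1$. If a place of $\Sigma$ splits completely, then $d\ge2$ and
$X_{K,\Sigma}$ has a free summand, so its Fitting ideal is zero. We may thus
assume that $\Sigma$ contains no complex place.

Take $T=\{t\}$ with $t\notin\Sigma$ prime to $|\mu_K|$. Let $V$ consist of
$S_\infty\setminus\Sigma$ and of finitely many odd primes outside $\Sigma\cup T$
that split completely in $K$, and put $S=\Sigma\cup V$. By Chebotarev's theorem
we can arrange that $\Cl_{K,S,T}=0$, and that $K$ is the largest multiquadratic
extension of $k$ that is unramified outside $S$ and split at $V$. It then
suffices to show that $I^V_{S,T}\subseteq\Lambda$ for this one datum. The
$S$-class field of $k$ lies in $K$ and is split at $\Sigma$, so
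\begin{equation}\label{pid}
\Cl_{k,S}=0 .
\end{equation}

\subsection{Kummer cocycles}

Fix $\bar k\subset\C$, put $\be(x)=\exp(2\pi ix)$, and trivialise $\Z_2(1)$ by
$(\be(2^{-n}))_n$. Write $\cyc$ for the $2$-adic cyclotomic character of the
absolute Galois group $G_k$. We identify $k^\times/2=k^\times/k^{\times2}$ with
the group of characters of $G_k$ of order at most two.

Call $\chi\in\widehat G$ \emph{admissible} if $L_S(\chi,s)$ vanishes to order
exactly $r$ at $s=0$. This happens in two cases: if $\chi$ is split at no place
of $\Sigma$, when we put $n_\chi=1$; and if $\chi=1$ and $d=1$, when we put
$n_\chi=-1$. For admissible $\chi$, with fixed field $L$, put
\[
h_\chi=|\Cl_{L,S}|,\qquad
\cU_\chi=\{\eta\in\cO_{L,S}^\times\mid g(\eta)=\eta^{\chi(g)}\text{ for all }g\in G_k\},
\qquad M_\chi=\be^{-1}(\cU_\chi).
\]
The group $M_\chi\subset\C$ has a basis $x_0,\dots,x_r$ such that
$x_0=|(\cU_\chi)_{\rm tor}|^{-1}$ and
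$R_\chi=\det(\log|\be(x_l)|_{w_j})_{1\le j,l\le r}$ is positive. For $g\in G_k$
define a homomorphism $c_g\colon M_\chi\to\Z_2$ by
\begin{equation}\label{kummer}
g\big(\be(x/2^n)\big)^{\chi(g)}=\be\big((x+c_g(x))/2^n\big)\quad\text{for all }n .
\end{equation}
Note that $c_g(1)=\chi(g)\cyc(g)-1$. For $\bg=(g_0,\dots,g_r)\in G_k^{r+1}$ put
\[
\Delta_\chi(\bg)=\det\big(c_{g_j}(x_l)\big)_{0\le j,l\le r},\qquad
\Theta(\bg)=\sum_{\chi\text{ admissible}}n_\chi2^{d-1}h_\chi\Delta_\chi(\bg)\,e_\chi
\in\Q_2[G].
\]

\begin{lem}\label{cnf}
If $\chi$ is admissible, then
$\lim_{s\to0}s^{-r}L_S(\chi,s)=n_\chi2^{d-1}h_\chi R_\chi x_0$.
\end{lem}

\begin{proof}
For $\chi=1$ this is the class number formula. Let $\chi\neq1$. The group
$H^1(L/k,\cO_{L,S}^\times)$ embeds in $\Cl_{k,S}=0$, so $a\mapsto a/\bar a$
induces an isomorphism $\cO_{L,S}^\times/\cO_{k,S}^\times\cong\cU_\chi$. On
logarithms this map corresponds to the surjection $X_{L,S}\to\Z^r$,
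$y\mapsto(y_{w_j}-y_{\bar w_j})_j$. The inclusion of $k$ in $L$ corresponds to
$v\mapsto\sum_{w\mid v}[L_w:k_v]w$. This embeds $X_{k,S}$ in the kernel of the
surjection with index $2^{d-1}$, as one sees by reducing the coefficients above
$\Sigma$ modulo $2$. Covolume divided by the order of torsion is multiplicative
in exact sequences, so
\[
R_{L,S}/|\mu_L|=2^{d-1}\,(R_{k,S}/|\mu_k|)\,R_\chi x_0 .
\]
Now divide the class number formula for $L$ by that for $k$, and use \eqref{pid}.
\end{proof}

\begin{prop}\label{minors}
Every element of $I^V_{S,T}$ is a $\Lambda$-linear combination of elements
$\Theta(\bg)$. Moreover, in each variable,
\begin{equation}\label{cocycle}
\Theta(\dots,gg',\dots)=\Theta(\dots,g,\dots)+\cyc(g)g\cdot\Theta(\dots,g',\dots).
\end{equation}
\end{prop}

\begin{proof}
By Shapiro's lemma and Kummer theory, $H^1(k,\Lambda(1))$ is the $2$-adic
completion of $K^\times$. It contains $\Z_2\otimes\cO_{K,S}^\times$ with torsion
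free quotient. Let $\fZ$ be the module of continuous cocycles
$G_k\to\Lambda(1)$ whose class lies in this submodule. It is an extension of
$\Z_2\otimes\cO_{K,S}^\times$ by $\Lambda c^0$, where $c^0(g)=\cyc(g)g-1$. A
cocycle in $\fZ$ with all values in $2\Lambda$ lies in $2\fZ$. Since
$\Hom_\Lambda(\fZ,\Lambda)\cong\Hom_{\Z_2}(\fZ,\Z_2)$, the evaluation maps
$\ev_g$ therefore generate $\Hom_\Lambda(\fZ,\Lambda)$.

The element $c^0\wedge\varepsilon^V_S$ of
$\Q\otimes\bigwedge^{r+1}_\Lambda\fZ$ is well defined. Let $c\in\fZ$ have class
$a\in\cO_{K,S}^\times$, let $\chi$ be admissible, and write
$\prod_{\sigma\in G}\sigma(a)^{\chi(\sigma)}=\be(x)$. The cocycles $\chi\circ c$
and $g\mapsto c_g(x)$ have the same class on $G_K$, so they differ by a
$\Q_2$-multiple of $g\mapsto c_g(1)$. Also $\chi$ maps the $w_j$-coordinate of
$\rho(a)$ to $-\log|\be(x)|_{w_j}$. Lemma \ref{cnf} now gives
\[
(\ev_{g_0}\wedge\dots\wedge\ev_{g_r})(c^0\wedge\varepsilon^V_S)=(-1)^r\Theta(\bg),
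\]
and \eqref{cocycle} follows from the cocycle relation.

Let $\varphi\in G_k$ be a Frobenius element above $t$. Cocycles in $\fZ$ vanish
on inertia at $t$. So the class of $c$ is trivial at $t$, that is, lies in
$\Z_2\otimes\cO_{K,S,T}^\times$, exactly when
$\ev_\varphi(c)\in\Lambda c^0(\varphi)$. As $c^0(\varphi)$ is not a zero
divisor, $\ker(\ev_\varphi)$ maps isomorphically onto
$\Z_2\otimes\cO^\times_{K,S,T}$. Homomorphisms $f_1,\dots,f_r$ from this kernel
to $\Lambda$ extend to $\fZ$, because the quotient is torsion free. Since
$\varepsilon^V_{S,T}=-c^0(\varphi)\varepsilon^V_S$, we obtain
\[
(f_1\wedge\dots\wedge f_r)(\varepsilon^V_{S,T})
=-(\ev_\varphi\wedge f_1\wedge\dots\wedge f_r)(c^0\wedge\varepsilon^V_S).
\]
It remains to express each $f_j$ in terms of the maps $\ev_g$.
\end{proof}

\subsection{Auxiliary primes}

For a finite set $W$ of odd primes outside $S$, let $A_W\subset k^\times/2$ be
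the group of characters that are unramified outside $S\cup W$ and split at $V$.
Thus $A_\emptyset=\widehat G$. Let $r_c$ and $r_f$ be the numbers of complex and
of finite places in $V$, and let $f$ be the sum of $[k_v:\Q_2]$ over the dyadic
places $v\notin S$.

\begin{lem}\label{primes}
To prove that $\Theta(\bg)\in\Lambda$ for all $\bg$, one may assume that
\begin{enumerate}[label=(\roman*)]
\item $\Sigma$ contains a finite place $v_0$,
\item $g_0,\dots,g_r$ are Frobenius elements at places of $\bar k$ above
distinct odd primes $\fq_0,\dots,\fq_r\notin S$,
\item the set $W=\{\fq_0,\dots,\fq_r\}$ satisfies
$\dim_{\mathbb F_2}A_W=d+r+1+r_c-r_f-f$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\delta=\sum_{v\in\Sigma}\dim(k_v^\times/2)$. The numbers
$\dim(k_v^\times/2)-2$ vanish at odd places and sum to zero over all places, so
$\delta=2d+r+r_c-r_f-f$. Let $B_W$ be the kernel of
\[
\cO_{k,S\cup W}^\times/2\longrightarrow\prod_{v\in\Sigma\cup W}k_v^\times/2 .
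\]
By \eqref{pid} and class field theory the cokernel is dual to $A_W$. Hence
\begin{equation}\label{dim}
\dim A_W=\delta+|W|-d-r+\dim B_W .
\end{equation}
The group $\widehat G$ embeds in $\prod_{v\in\Sigma}k_v^\times/2$. By the
reciprocity law its image is isotropic for the product of the Hilbert symbols
(an argument that goes back to \cite{AF67}). So $2m\le\delta$.

If $m\le d-1$, then all character values of $\Theta(\bg)$ are divisible by
$|G|$, and $\Theta(\bg)\in\Lambda$. Let $m\ge d$. Then $\delta\ge2d$, which gives
(i), and \eqref{dim} gives $\dim B_\emptyset\le r$.

Kummer theory provides a surjection $G_k\to\Hom(B_\emptyset,\pm1)$. Suppose that
the images of the $g_j$ span a proper subspace. They are linearly dependent, so
some $g_j$ can be omitted without changing the span. Write this $g_j$ as $gg'$
with the images of both $g$ and $g'$ outside the span, and apply
\eqref{cocycle}. By repeating this step we may assume that the images span.

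The function $\Theta$ is continuous and factors through the maximal extension of
$k$ unramified outside $S$ and $2$. Chebotarev's theorem therefore lets us
assume (ii) as well. An element of $B_W$ is a square at each $\fq_j$. By
\eqref{pid} it comes from $B_\emptyset$, and it is killed by every $g_j$. Thus
$B_W=0$, and (iii) follows from \eqref{dim}.
\end{proof}

\section{Classes in equivariant $K$-homology}\label{sec3}

\subsection{A fixed point formula}\label{fpf}

Let $E$ be the $2$-completion of the periodic complex $K$-theory spectrum.
Degrees are taken modulo two. For a finite-dimensional locally compact
polyhedron $X$, let
$E^\lf(X)=\operatorname{holim}_{A}E\wedge X/(X\setminus A)$, with $A$ running
over compact subsets, be its Borel--Moore homology spectrum. If a discrete group
$\Pi$ acts on $X$, we take homotopy fixed points and put
\[
E^\Pi_*(X)=\pi_*\big(E^\lf(X)^{h\Pi}\big).
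\]
Actions of finite groups will always be triangulable.

We use the usual formalism of equivariant Borel--Moore homology: push-forward
along proper maps, pull-back along local homeomorphisms, the exact sequence of a
closed subspace, external products, restriction and transfer. One has
$E_*^\Pi(\Pi/H)=E^{-*}(BH)$. An invariant spin or complex structure on a
manifold gives a fundamental class. Complex representations give classes in
$E^0(B\Pi)$, and on these transfer is induction. If $\Pi$ acts freely, properly
and cocompactly, then $E^\Pi_*(X)=E_*(\Pi\backslash X)$, and we write
$\int_{\Pi\backslash X}$ for push-forward to a point.

Let $\Omega$ be the field $\Q_2\otimes\Q(\mu_{2^\infty})$. Let $\gamma\in\Pi$
generate a finite $2$-group $C$, and let $U$ be a subgroup of finite
cohomological dimension of the centraliser $Z_\Pi(\gamma)$. Evaluation of
characters at $\gamma$ makes $\Omega$ a flat algebra over
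$E^0(BC)=\Z_2[\widehat C]$. As in \cite{AS68}, push-forward from the fixed locus
is an isomorphism
\begin{equation}\label{loc}
\Omega\otimes_{\Z_2}E^U_*(X^\gamma)
=\Omega\otimes_{E^0(BC)}E_*^{C\times U}(X^\gamma)
\xrightarrow{\ \sim\ }\Omega\otimes_{E^0(BC)}E_*^{C\times U}(X).
\end{equation}
Indeed, if $\gamma\ne1$ and $\psi$ is the character of $C$ of order two, then
$\psi$ is trivial on all $C$-stabilisers in $X\setminus X^\gamma$. The skeletal
filtrations show that a power of $1-\psi$ kills
$E^{C\times U}_*(X\setminus X^\gamma)$, and $1-\psi(\gamma)\ne0$.

The \emph{symbol} $\xi_\gamma$ of $\xi\in E_*^\Pi(X)$ is the preimage under
\eqref{loc} of the restriction of $\xi$. Symbols are compatible with products
and proper push-forward. If $U\cong\Z^n$, the Chern character identifies
$\Omega\otimes E^*(BU)$ with $H^*(U,\Omega)$, and the symbol of a representation
is the trace of $\gamma$, placed in $H^0$.

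\begin{prop}\label{index}
Let $\Pi$ act properly and cocompactly on $X$, and let $\Pi'$ be a normal
subgroup of finite index and finite cohomological dimension. For
$\xi\in E_0^\Pi(X)$ one has
\[
\sum_{(\gamma)}\frac1{[Z_\Pi(\gamma):U_\gamma]}
\int_{U_\gamma\backslash X^\gamma}\xi_\gamma\ \in\Z_2 ,
\]
where $U_\gamma=Z_\Pi(\gamma)\cap\Pi'$ and the sum is over the conjugacy classes
of elements of $2$-power order.
\end{prop}

\begin{proof}
Put $F=\Pi/\Pi'$ and $M=\Pi'\backslash X$. Push $\xi\in E^F_0(M)$ forward to
$\vartheta\in E^0(BF)$. By \cite{At61}, the symbols $\vartheta_\phi$ at the
$2$-elements $\phi\in F$ are the values of a $\Z_2$-linear combination of
characters. By Frobenius's theorem their sum lies in $|F|\Z_2$.

On the other hand $\vartheta_\phi=\int_{M^\phi}\xi_\phi$. The space $M^\phi$ is
the disjoint union of the $U_\gamma\backslash X^\gamma$, where $\gamma$ runs over
the $\Pi'$-classes of lifts of $\phi$ of finite order. Finally, the $\Pi$-class
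of $\gamma$ consists of $|F|/[Z_\Pi(\gamma):U_\gamma]$ classes under $\Pi'$.
\end{proof}

The terms of this sum do not change if $U_\gamma$ is replaced by a subgroup of
finite index, since the Chern character of a permutation representation is its
degree.

We also need homology with coefficients. Let $\mathcal R$ be the commutative ring
spectrum of maps from $B\SL_2(\C)$, formed with the usual topology, to $E$. It
is even, and $\pi_0\mathcal R=\Z_2[[u]]$ with $u$ the class of the standard
representation. By \cite[Prop.~3.1]{Str99}, the cone of a non-zero-divisor in an
even commutative ring spectrum has a product over that ring which is unital and
associative up to homotopy. Fix such a product on $Q=\mathcal R/u$. It need not
be commutative. For $\Pi\to\SL_2(\C)$ put
$Q^\Pi_*(X)=\pi_*(Q\wedge_{\mathcal R}E^\lf(X)^{h\Pi})$. These groups have
associative external products, and there is an exact sequence
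\[
E^\Pi_{n+1}(X)\longrightarrow Q^\Pi_{n+1}(X)\xrightarrow{\ \partial\ }
E^\Pi_n(X)\xrightarrow{\ u\ }E^\Pi_n(X).
\]
In particular \eqref{loc} holds for $Q$, and so $Q$-classes have symbols.

Let $\gamma\in\SL_2(\C)$ have order four, or equivalently trace zero. The symbol
of $u$ is then zero, so $\Omega\otimes_{E^0(BC)}Q_*^C(\mathrm{pt})$ has a basis
$1,\epsilon$ with $\epsilon$ odd and $\partial\epsilon=1$. For reasons of parity
$\epsilon^2\in\Omega$. Write $z$ for the character by which the centraliser of
$\gamma$ acts on the $i$-eigenline of $\gamma$. Suppose that an abelian group
$U$ maps to this centraliser, and that $x\colon U\to\C$ is a homomorphism with
$z=\be(x/2)$ on $U$. The characters $\be(sx/2)$, for $0\le s\le1$, deform the map
$C\times U\to\SL_2(\C)$ to one that factors through $C$. Transporting $\epsilon$
along this deformation gives a class $\epsilon_x$ for $C\times U$ with
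\begin{equation}\label{eps}
\partial\epsilon_x=1,\qquad\epsilon_x^2\in\Omega .
\end{equation}

\subsection{Local classes}

For a place $v$ of $k$ fix an embedding $\bar k\to\bar k_v$. Let $\cG_v$ be the
preimage of $\PGL_2(k_v)$ in $\SL_2(\bar k_v)$, regarded as a discrete group.
Its elements are the matrices $b/\sqrt{\det b}$ with $b\in\GL_2(k_v)$. Let
$\cX_v$ be hyperbolic $3$-space, the hyperbolic plane or the Bruhat--Tits tree,
according as $v$ is complex, real or finite.

An element $\gamma=b/\sqrt{\det b}$ of order four has a \emph{type}
$a=-\det b\in k_v^\times/2$, which determines its conjugacy class. We call
$\gamma$ \emph{split} if $a=1$. Its centraliser modulo $\pm1$ is
$k_v[b]^\times/k_v^\times$. The character $z^2$ identifies this group with
$k_v^\times$ if $\gamma$ is split, and with the elements of norm one in
$k_v(\sqrt a)$ otherwise.

If $\gamma$ is split, let $\ell_\gamma\subset\cX_v$ be the line joining its
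eigenlines, oriented towards the $i$-eigenline. The centraliser translates
$\ell_\gamma$ by a fixed positive multiple of $\log|z^2|_v$. For non-dyadic $v$
the fixed set $\cX_v^\gamma$ is $\ell_\gamma$ if $\gamma$ is split, and a point
otherwise. For dyadic $v$ it is a bounded neighbourhood of $\ell_\gamma$ or a
finite tree. In this subsection symbols are taken with respect to any finitely
generated torsion free subgroup $U$ of the centraliser.

Two observations will be used at an odd place $v$, with residue field
$\mathbb F_q$. First, $\cG_v$ is transitive on the vertices, on the midpoints of
edges and on the half-edges. Let $\cK$, $\cN$ and $\cI=\cK\cap\cN$ be the
standard stabilisers. There is an exact sequence
\begin{equation}\label{tree}
E_1^{\cG_v}(\cX_v)\to E^0(B\cI)\xrightarrow{(\Ind,\,-\Ind)}
E^0(B\cK)\oplus E^0(B\cN)\to E_0^{\cG_v}(\cX_v).
\end{equation}
Elements of $\cI$ have upper triangular reduction. We write $\mu$ for the
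character of $\cI$ given by the Teichm\"uller lift of the upper left entry.

Second, the centraliser $Z$ of $\gamma$ is $Z^c\times\Z$ if $\gamma$ is split,
and $Z^c$ otherwise. Here $Z^c=Z_0\times Z_1$ is compact, $Z_0$ is a finite
cyclic $2$-group containing $\gamma$, and $Z_1$ is profinite of odd order. In
particular $Z_1$ is uniquely $2$-divisible, and so has trivial homology modulo
$2$. The argument for \eqref{loc} applies with $Z$ in place of $C\times U$ and
$E^0(BZ_0)$ in place of $E^0(BC)$, if one takes for $\psi$ a character of $Z_0$
with kernel $\pm1$. Hence the symbol of any $\cG_v$-equivariant class comes from
\begin{equation}\label{small}
\Omega\otimes_{E^0(BZ_0)}E^Z_*(\cX_v^\gamma)=
\begin{cases}
\Omega\,p\oplus\Omega\,[\ell_\gamma]&\text{if $\gamma$ is split,}\\
\Omega\,p&\text{otherwise.}
\end{cases}
\end{equation}
The even class $p$ is that of the set of vertices of $\ell_\gamma$ in the first
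case, and that of the fixed point in the second.

\begin{lem}\label{local}
\begin{enumerate}[label=(\alph*)]
\item For $v\in V$ there is $\xi_v\in E_1^{\cG_v}(\cX_v)$ whose symbol at an
element $\gamma$ of order four is zero if $\gamma$ is not split. If $\gamma$ is
split, the symbol is
\[
\pm\tfrac i2[\ell_\gamma],\qquad\pm i[\ell_\gamma],\qquad\pm2i[\ell_\gamma]
\]
for $v$ complex, real and finite respectively. The sign does not depend on
$\gamma$.
\item For $v\in\Sigma$ there is $\xi_v\in E_0^{\cG_v}(\cX_v)$ whose symbol is
zero if $\gamma$ is split, and is the class of a point otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The signs are independent of $\gamma$ because all split elements are
conjugate. For complex $v$ take the fundamental class of the invariant spin
structure on $\SL_2(\C)/\mathrm{SU}_2$. The Euler class of the normal bundle of
$\ell_\gamma$ is the difference of its half-spin bundles. It has symbol
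$\pm(i-i^{-1})$, and dividing by this gives the claim.

For real $v$, hyperbolic $3$-space is $\cX_v\times\R$, with $\cG_v$ acting on
$\R$ by $\sgn=\sgn(\det b)$. The Bott class of the complex sign representation
restricts to a compactly supported class in $K^0_{\Z/2}(\R)$ with value $1-\sgn$
at the origin. Cap it with the previous fundamental class and project to
$\cX_v$. For split $\gamma$ this multiplies the symbol by $1-\sgn(\gamma)=2$.
For non-split $\gamma$ the centraliser lies in $\ker(\sgn)$, where the class
vanishes because $K^0_c(\R)=0$.

A finite place in $V$ is odd. The characters $\mu$ and $\mu^{-1}$ induce
isomorphic representations of $\cK$, and also of $\cN$. By \eqref{tree},
$\mu-\mu^{-1}$ lifts to a class $\xi_v$. By \eqref{small} its symbol is zero in
the non-split case and a multiple of $[\ell_\gamma]$ in the split case.
Restriction to an open half-edge shows that the multiple is $\pm(i-i^{-1})$.

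(b) For finite $v$ we imitate the Euler--Poincar\'e function of \cite{Ko88}.
Subdivide the tree at its midpoints, and take the class of all vertices minus
the class of the centres of all edges. If $\gamma$ is not split, the symbol is
the Euler characteristic of a finite tree. If $\gamma$ is split, its centraliser
fixes an end. Joining each vertex to the centre of the edge that leaves it
towards this end shows that the class vanishes on the centraliser.

For real $v$ take the transfer from $\ker(\sgn)$ of the complex fundamental class
of $\cX_v$. It is killed by $1-\sgn$, so its symbol at a split element is zero.
A non-split element is a rotation by $\pi$, and the symbol there is
$\frac12+\frac12$.
\end{proof}

The next result deals with dyadic places outside $S$. Let $\kappa$ be a virtual
character of $\PGL_2(\cO_v)$. If $\gamma$ fixes a vertex $y$, we write
$\kappa(\gamma,y)$ for the value of $\kappa$ on $\gamma$ after moving $y$ to the
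standard vertex. We map the fixed vertices to the vertices of $\ell_\gamma$ by
nearest point projection if $\gamma$ is split, and to a single point otherwise.
The fibres are finite.

\begin{lem}\label{dyadic}
For dyadic $v$ there is a virtual character $\kappa_v$ of a finite quotient of
$\PGL_2(\cO_v)$ with the following property. For $\gamma$ of order four, the sum
of $\kappa_v(\gamma,y)$ over any fibre is $2^{[k_v:\Q_2]}$ if the type of
$\gamma$ is unramified, and $0$ otherwise.
\end{lem}

\begin{proof}
Let $\mathfrak p$ be the maximal ideal, $q$ its norm and
$\nu=\operatorname{ord}_v(2)$, so that $q^\nu=2^{[k_v:\Q_2]}$. For $0\le j<\nu$
the group $O_j=\cO_v^{\times2}(1+\mathfrak p^{2j+1})$ has index $q^j$ in
$\cO_v^\times$. So the function $N_j$ that equals $q^j$ if $-\det b\in O_j$, and
$0$ otherwise, is a virtual character. Let $\pi$ be the permutation character on
the neighbours of the standard vertex, and put
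\[
\kappa_v=1-(2-\pi)\sum_{0\le j<\nu}N_j .
\]
If the type $a$ has odd valuation, no vertex is fixed. Let $a$ be a unit, and let
$\mathfrak p^c$ be the conductor of the order $\cO_v[X]/(X^2-a)$. The fixed
vertices are those within distance $c$ of a vertex stable under the maximal
order. Counting vertices and edges shows that the sum of $2-\pi$ over a fibre is
$0$ if $\gamma$ is split and $2$ otherwise. Write $s_n=1+q+\dots+q^{n-1}$.

If $a$ is unramified, then $c=\nu$ and $a$ lies in every $O_j$. The required sum
is $1+(q-1)s_\nu=q^\nu$ in the split case, and $1+(q+1)s_\nu-2s_\nu=q^\nu$ in
the inert case. If $a$ is ramified, then up to squares
$\operatorname{ord}_v(a-1)=2c+1$ with $c<\nu$, and $a\in O_j$ exactly for
$j\le c$. There are $2s_{c+1}$ fixed vertices, and the sum is
$2s_{c+1}-2s_{c+1}=0$.
\end{proof}

Now let $\fq$ be an odd prime of norm $q$, and let
$g\in\mathrm{Gal}(\bar k_\fq/k_\fq)$ be a Frobenius element. Fix an isomorphism
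of fields $\bar k_\fq\cong\C$ that is the identity on $\bar k$. It embeds
$\cG_\fq$ in $\SL_2(\C)$. For $\gamma$ of type $\chi$, formula \eqref{kummer}
then defines $c_g(x)$ whenever $\be(x)$ is a value of $z^2$ on the centraliser
of $\gamma$.

\begin{lem}\label{aux}
There is $\xi_\fq\in Q_1^{\cG_\fq}(\cX_\fq)$ with the following property. Let
$\gamma$ have order four and unramified type $\chi$, and let $x\colon U\to\C$ be
a homomorphism with $z=\be(x/2)$. Then, up to adding a constant multiple of
$[\ell_\gamma]$ if $\gamma$ is split, the symbol of $\xi_\fq$ is pushed forward
from the set of fixed vertices, with coefficient
\[
\tfrac12\big(c_g(1)\,\epsilon_x+\iota\cdot c_g\circ x\big)
\]
at each of them. Here $c_g\circ x$ is regarded as a class in $H^1$ of the
stabiliser of the vertex in $U$, and $\iota=\pm i$ is a universal constant.
\end{lem}

\begin{proof}
\emph{Step 1.} Consider three permutation characters of $\PGL_2(\mathbb F_q)$:
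$\vartheta_1$ on unordered pairs of distinct points of
$\mathbb P^1(\mathbb F_q)$, $\vartheta_2$ on the cosets of the subgroup generated
by a non-split involution, and the regular character $\vartheta_3$. The
$\Z_2$-linear combination
$\vartheta=\vartheta_1-\vartheta_2+\frac{q-1}{2q}\vartheta_3$ takes the following
values on elements of $2$-power order.
\[
\begin{array}{c|c|c|c|c}
\text{identity}&\text{split, order }2&\text{non-split, order }2&
\text{split, order}>2&\text{non-split, order}>2\\\hline
(q+1)/2&(q+1)/2&-(q+1)/2&1&0
\end{array}
\]

\emph{Step 2.} We claim that
\begin{equation}\label{brauer}
\Ind_\cI^\cK\mu=u\vartheta\ \text{ in }E^0(B\cK),\qquad
\Ind_\cI^\cN\mu=u\ \text{ in }E^0(B\cN).
\end{equation}
This is a form of Brauer lifting, as used by Quillen \cite{Qu71}. Let $O$ be the
ring of integers of the maximal multiquadratic extension of $k_\fq$. By Suslin's
rigidity theorem \cite{Su84}, reduction to the residue field induces an
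equivalence on $2$-completed algebraic $K$-theory. The class in $E^0$ of a
representation over $O$ is the image of its class in algebraic $K$-theory. It
therefore depends only on the reduction of the representation.

Let $\varpi$ be a uniformiser of $k_\fq$. After conjugation by
$\operatorname{diag}(\sqrt\varpi,1)$, the standard representation of $\cN$ is
defined over $O$ and has the same reduction as $\Ind_\cI^\cN\mu$. This gives the
second identity.

The first may be checked on the preimage in $\cK$ of a Sylow $2$-subgroup $H$ of
the reduction of $\cK$, because this preimage has odd index. Its projection to
$H$ has a section, since the kernel is profinite of odd order. So on this
preimage $u$ is inflated from the Brauer character of the standard
representation of $H$. The characters $u\vartheta$ and $\Ind\mu$ agree on $H$.
Indeed, both equal $\pm(q+1)$ at $\pm1$, both equal the sum of the lifted
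eigenvalues at the other elements with a fixed point on
$\mathbb P^1(\mathbb F_q)$, and both vanish elsewhere. This proves
\eqref{brauer}.

\emph{Step 3.} Let $y\in E_0^{\cG_\fq}(\cX_\fq)$ be the image of $(\vartheta,-1)$
in \eqref{tree}. By \eqref{brauer} we have $uy=0$, so we can choose $\xi_\fq$
with $\partial\xi_\fq=y$. The symbol of $y$ is $(\frac{q+1}2-1)p$ if $\gamma$ is
split, and $-\frac{q+1}2p$ if not. In both cases it is $\frac12c_g(1)p$.

Let $\epsilon_\fq$ be the unique element of
$\Omega\otimes_{E^0(BZ_0)}Q_1^{Z^c}(\mathrm{pt})$ with $\partial\epsilon_\fq=1$.
By \eqref{small} and the exact sequence for $Q$, the symbol of $\xi_\fq$ is a
multiple of $[\ell_\gamma]$ plus the class on the fixed vertices with
coefficient $\frac12c_g(1)\epsilon_\fq$.

\emph{Step 4.} It remains to show that
$\epsilon_\fq-\epsilon_x=\iota\,(c_g\circ x)/c_g(1)$ on $U\cap Z^c$. By
naturality we may replace this group by
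$M=\{x\in\C\mid\be(x/2)\in z(Z^c)\}$, with its evident maps to $Z^c$ and to $\C$.
The group $M$ is an extension of $Z_1$ by an infinite cyclic group containing
$\Z$. So $BM$ has the mod $2$ homology of a circle, and
$E^{-1}(BM)=\Hom(M,\Z_2)$ has rank one. As $\partial(\epsilon_\fq-\epsilon_x)=0$
and $c_g(1)=\pm q-1\ne0$, the difference is an $\Omega$-multiple of $c_g$.

We find the multiple by restricting to the subgroup $2\Z$, which maps trivially
to $Z^c$. There $\epsilon_\fq$ is the pull-back of $\epsilon$, whereas
$\epsilon_x$ is its transport along the closed loop of characters $\be(sx/2)$.
This loop defines a line bundle $\mathcal L$ of degree $\pm1$ on the torus
$S^1\times B(2\Z)$. Transport along a loop changes the null-homotopy $\epsilon$
of $u$ by the class that $u$ sweeps out, namely
\[
i\mathcal L+i^{-1}\mathcal L^{-1}=2i(\mathcal L-1).
\]
Thus $\epsilon_\fq-\epsilon_x$ takes the value $\pm2i$ on $2\in M$. This last
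computation involves neither $\fq$ nor $\gamma$, so the sign is universal.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{sec4}

We work under the assumptions of Lemma \ref{primes} and put $P=S\cup W$. We
choose the embeddings $\bar k\to\bar k_v$ so that they induce the places
$w_1,\dots,w_r$ at $V$ and the Frobenius elements $g_0,\dots,g_r$ at $W$. Let
$\Gamma\subset\cG\subset\SL_2(\bar k)$ be the preimages of
$\PGL_2(\cO_{k,P})\subset\PGL_2(k)$. An element of $\cG$ of order four has a type
$a\in k^\times/2$, which again determines its conjugacy class. The group $\Gamma$
acts properly on
\[
\cX'\times\cX_{v_0},\qquad\text{where }\ \cX'=\prod_{v\in P\setminus\{v_0\}}\cX_v .
\]
By Selberg's lemma it has a torsion free normal subgroup of finite index, and
such a subgroup has finite cohomological dimension.

\subsection{The cusps}

The action of $\Gamma$ is not cocompact, and we use the place $v_0$ to remedy
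this. For $\gamma$ of order four and type $a$, put $n(\gamma)=1$ if $a$ is not
split at $v_0$, and $n(\gamma)=-1$ if $a=1$. In both cases a torsion free subgroup
$U$ of finite index in $Z_\Gamma(\gamma)$ acts properly and cocompactly on
$\cX'^\gamma$, by Dirichlet's unit theorem.

\begin{prop}\label{cusp}
If $\xi\in E_0^\Gamma(\cX')$ satisfies $u\xi=0$, then
\[
\sum_{(\gamma)}\frac{n(\gamma)}{[Z_\Gamma(\gamma):U]}
\int_{U\backslash\cX'^\gamma}\xi_\gamma\ \in\Z_2,
\]
where the sum is over the conjugacy classes of elements of $\Gamma$ of order four
whose type is trivial or is not split at $v_0$.
\end{prop}

\begin{proof}
A point of $\cX_v$ is a norm on $k_v^2$ up to scaling. We scale it so that the
supremum of $|\det(\omega,\omega')|_v/(\|\omega\|\,\|\omega'\|)$ is $1$. By
\eqref{pid} each cusp $\mathfrak c\in\mathbb P^1(k)$ is spanned by a primitive
vector $\omega\in\cO_{k,P}^2$. Put
$\hgt_{\mathfrak c}=-\sum_{v\in P}\log\|\omega\|_v$, a function on
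$\cX'\times\cX_{v_0}$. The product formula gives
$\hgt_{\mathfrak c}+\hgt_{\mathfrak c'}\le0$ for $\mathfrak c\ne\mathfrak c'$.

Subdivide $\cX_{v_0}$ at its midpoints. Let $Y^+$ and $Y^-$ be the products of
$\cX'$ with the discrete sets of its vertices and of its edges, respectively.
Sending a vertex to the edge that leaves it towards $\mathfrak c$ is a
homeomorphism $m_{\mathfrak c}\colon Y^+\to Y^-$. We use it to transport
$\hgt_{\mathfrak c}$ to $Y^-$. The value on an edge is then the minimum of
$\hgt_{\mathfrak c}$ along that edge, so the sets $\{\hgt_{\mathfrak c}>0\}$ are
pairwise disjoint in $Y^-$ as well as in $Y^+$.

Put $\hgt=\max(0,\max_{\mathfrak c}\hgt_{\mathfrak c})$. This function is
continuous, piecewise analytic and $\Gamma$-invariant. The maps $m_{\mathfrak c}$
identify the subsets $\{\hgt>0\}$ of $Y^+$ and $Y^-$ equivariantly. By Mahler's
compactness criterion the subsets $\{\hgt\le1\}$ are compact modulo $\Gamma$.
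Glue the two spaces
\[
\{(y,s)\in Y^\pm\times\R\mid\pm s\ge\max(0,1-\hgt(y))\}
\]
along $s=0$ by this identification. Call the result $N$, and let $D\subset N$ be
the closed subset on which $|s|=1-\hgt(y)$. Then $\Gamma$ acts properly and
cocompactly on $D$, and $N\setminus D\to\cX'\times\R$ is a local homeomorphism.

Pull back $\xi\times[\R]$ and take its boundary, to obtain
$\tau(\xi)\in E_0^\Gamma(D)$. The two halves of $D$ occur with opposite signs,
and we normalise so that $Y^+$ counts positively. We apply Proposition
\ref{index} to $\tau(\xi)$. Since $u\tau(\xi)=0$, and the symbol of $u$ is
invertible when $\operatorname{tr}\gamma\ne0$, only elements $\gamma$ of order
four contribute. The set $N^\gamma$ is open and closed in the part of $N$ lying
over $\cX'^\gamma$. So $\tau(\xi)_\gamma$ is obtained from $\xi_\gamma$ by the
same construction, performed on fixed loci.

Suppose that the type of $\gamma$ is non-trivial. Then $\gamma$ fixes no cusp,
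so $\hgt$ vanishes on its fixed points. Hence $\tau(\xi)_\gamma$ is $\xi_\gamma$
times the class of the fixed vertices minus that of the fixed edges. If $\gamma$
is split at $v_0$, an end fixed by its centraliser gives an equivariant bijection
between these two sets, and the integral vanishes. Otherwise the fixed tree is
finite and contributes its Euler characteristic $1$.

Suppose that the type is trivial. Then $\gamma$ fixes exactly two cusps
$\mathfrak c,\mathfrak c'$, and $\cX'^\gamma$ retracts properly onto a product of
lines. The composite
\[
E^\lf(\cX'^\gamma)\xrightarrow{\ \tau\ }E^\lf(D^\gamma)\longrightarrow E^\lf(\cX'^\gamma)
\]
is already defined with the sphere spectrum in place of $E$, where it is a
$U$-equivariant self-map of a sphere. It is therefore multiplication by an
element of the stable cohomotopy group $\pi^0(BU)$, and rationally this is
multiplication by its degree. Over a general point, the degree is the number of
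fixed vertices with $\hgt<1$ minus the number of fixed edges with $\hgt<1$. Away
from the line joining $\mathfrak c$ and $\mathfrak c'$ we have
$m_{\mathfrak c}=m_{\mathfrak c'}$, so vertices and edges cancel in pairs. On the
line they form a bounded open interval, with one more edge than vertices. So the
degree is $-1$.
\end{proof}

\subsection{The congruence}\label{eval}

We can now prove Theorem \ref{core}. Restrict the classes of Lemmas \ref{local}
and \ref{aux} to $\cG$, and put
\[
\xi=\partial(\xi_{\fq_0}\times\dots\times\xi_{\fq_r})\times
\prod_{v\in S\setminus\{v_0\}}\xi_v\ \in E_0^{\cG}(\cX').
\]
The first product is defined because the embeddings $\cG_{\fq_j}\to\SL_2(\C)$
agree on $\cG$. By construction $u\xi=0$. Let $\kappa$ be the product of the
virtual characters $\kappa_v$ of $\Gamma$ over the dyadic places $v\notin S$. For
$a\in k^\times/2$, let $J(a)$ be the contribution of the elements of type $a$ to
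the sum in Proposition \ref{cusp} for the class $\kappa\xi$.

A character $\sigma$ of $k^\times/2$ defines a character
$b/\sqrt{\det b}\mapsto\sigma(\det b)$ of $\Gamma$, with value $\sigma(-a)$ on
elements of type $a$. Multiplying $\kappa\xi$ by it, we find that
\begin{equation}\label{cong}
\sum_a\sigma(a)J(a)\in\Z_2\qquad\text{for every }\sigma .
\end{equation}

\begin{lem}\label{terms}
One has $J(a)=0$ for $a\notin A_W$. There is a fourth root of unity $\zeta$ such
that $|A_W|\,J(\chi)=\zeta\cdot\chi(\Theta(\bg))$ for all $\chi\in\widehat G$.
\end{lem}

\begin{proof}
Fix $\gamma\in\cG$ of type $a$, with centraliser $Z$ in $\cG$. If $a\ne1$ is
split at $v_0$, then $J(a)=0$ by definition and $a$ is not admissible. We exclude
this case.

By \eqref{pid}, $\cG/\Gamma$ is the restricted product of the vertex sets of the
trees $\cX_v$ for $v\notin P$. The $\Gamma$-classes of type $a$ correspond to the
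$Z$-orbits on $(\cG/\Gamma)^\gamma$, and centralisers correspond to stabilisers.
This fixed set is empty unless $a$ has even valuation outside $P$, which we now
assume. It maps equivariantly, with finite fibres, onto the restricted product
$\mathcal J$ of the vertex sets of the lines $\ell_\gamma$ at the split places
outside $P$. By Lemma \ref{dyadic}, the sum of $\kappa$ over a fibre is $2^f$ if
$a$ is unramified outside $P$, and $0$ otherwise. In the second case $J(a)=0$. In
the first case
\begin{equation}\label{J}
J(a)=n(\gamma)\,2^f\,\frac{|Z\backslash\mathcal J|}{[Z_P:U]}
\int_{U\backslash\cX'^\gamma}\xi_\gamma ,
\end{equation}
where $Z_P\subset Z$ is the subgroup on which $z^2$ is a $P$-unit and $U$ is a
torsion free subgroup of finite index in it.

By Lemma \ref{local}, $\xi_\gamma=0$ unless $a$ is split at every place of $V$
and at no place of $\Sigma\setminus\{v_0\}$. This proves the first claim, and
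also the second for characters that are not admissible.

Now let $a=\chi\in\widehat G$ be admissible, so that $n(\gamma)=n_\chi$. Choose
a homomorphism $x\colon U\to\C$ with $z=\be(x/2)$. Up to a fourth root of unity
independent of $\chi$, the places in $S\setminus\{v_0\}$ contribute
$2^{r_f-r_c}[\R^r]$ to $\xi_\gamma$, where $\R^r$ is the product of the oriented
lines $\ell_\gamma$ at the places in $V$. Put
\[
\beta_j=\tfrac12\big(c_{g_j}(1)\epsilon_x+\iota\,c_{g_j}\circ x\big),
\]
and expand the product of the symbols at $W$ by Lemma \ref{aux}.

Consider a term in which $[\ell_\gamma]$ is chosen at $n$ of the primes in $W$.
It is supported on tori of dimension $r+n$. Up to a constant, its coefficient is
$\partial$ of a product of $r+1-n$ of the $\beta_j$. The classes $c_{g_j}\circ x$
have degree one and anticommute with $\epsilon_x$, and $\partial$ kills even
powers of $\epsilon_x$. So \eqref{eps} shows that the coefficient lies in
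cohomological degrees at most $r-n$. Only the term with $n=0$ can therefore have
non-zero integral.

That term is supported on copies of the torus $U_S\backslash\R^r$, where
$U_S=U\cap Z_S$ and $Z_S$ is the preimage of $\cU_\chi$ under $z^2$. There is one
copy for each $U$-orbit on the product $\mathcal J'$ of the sets of fixed
vertices at $W$. For $\chi\ne1$, the set $\mathcal J\times\mathcal J'$ is a torsor
under the group of fractional ideals of $\cO_{L,S}$ modulo those of $\cO_{k,S}$,
and $Z/\pm1=L^\times/k^\times$ acts through principal ideals. For $\chi=1$ it is
a torsor under the ideals of $\cO_{k,S}$, with $Z/\pm1=k^\times$. In both cases
\eqref{pid} shows that there are $h_\chi$ orbits. Hence
\begin{equation}\label{count}
\frac{|Z\backslash\mathcal J|\cdot|U\backslash\mathcal J'|}{[Z_P:U]}
=\frac{h_\chi}{[Z_S:U_S]} .
\end{equation}

Let $t_1,\dots,t_r$ be a basis of $U_S$ that is positively oriented in $\R^r$.
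This means that $\det(\log|z(t_l)^2|_{w_j})>0$. The part of degree $r$ of
$\partial(\beta_0\cdots\beta_r)$ comes from the terms with exactly one factor
$\epsilon_x$. Up to a sign depending only on $r$, its integral over
$U_S\backslash\R^r$ is thus
\[
\frac{\iota^r}{2^{r+1}}
\det\big(c_{g_j}(1),c_{g_j}(x(t_1)),\dots,c_{g_j}(x(t_r))\big)_{0\le j\le r}
=\frac{\iota^r}{2^{r+2}}\,[Z_S:U_S]\,\Delta_\chi(\bg).
\]
For the equality, note that $1,x(t_1),\dots,x(t_r)$ have the same orientation as
$x_0,\dots,x_r$, and span a subgroup of $M_\chi$ of index
$[\cU_\chi:z^2(U_S)]=\frac12[Z_S:U_S]$. Combining this with \eqref{J} and
\eqref{count}, we obtain
\[
J(\chi)=\zeta\,n_\chi\,2^{f+r_f-r_c-r-2}\,h_\chi\Delta_\chi(\bg)
=\zeta\,2^{-(d+r+1+r_c-r_f-f)}\chi(\Theta(\bg)),
\]
with $\zeta$ a fourth root of unity independent of $\chi$. Lemma
\ref{primes}\,(iii) completes the proof.
\end{proof}

Fix $\sigma_0\in G$, and regard it as a character of $\widehat G\subset A_W$. Sum
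\eqref{cong} over the $|A_W|/|G|$ extensions of $\sigma_0$ to $A_W$. By Lemma
\ref{terms} the result is
\[
\frac{\zeta}{|G|}\sum_{\chi\in\widehat G}\chi(\sigma_0)\,\chi(\Theta(\bg))\in\Z_2 .
\]
Up to the unit $\zeta$, this number is the coefficient of $\sigma_0$ in
$\Theta(\bg)$. So $\Theta(\bg)\in\Lambda$. By Lemma \ref{primes} and Proposition
\ref{minors} it follows that $I^V_{S,T}\subseteq\Lambda$. This proves Theorem
\ref{core}, and with it the Rubin--Stark Conjecture for all multiquadratic
extensions. \qed

\subsection{Annihilation of class groups}

The remaining step is the familiar one of adding a split prime, as in
\cite[\S\,5]{Ru96} and \cite[\S\,4]{BM23}. Let $(S,V,T)$ be any Rubin datum, and
let $\Phi=f_1\wedge\dots\wedge f_r$ with
$f_j\in\Hom_{\Z[G]}(\cO^\times_{K,S,T},\Z[G])$. Every ray class of $K$ modulo $T$
contains a prime $w$ above a place $v\notin S\cup T$ that splits completely in
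$K$. Put $S'=S\cup\{v\}$ and $V'=V\cup\{v\}$. The $f_j$ extend to
$\cO^\times_{K,S',T}$, because the quotient by $\cO^\times_{K,S,T}$ is torsion
free.

By the Rubin--Stark Conjecture for $(S',V',T)$, every homomorphism
$\cO^\times_{K,S',T}\to\Z[G]$ is integral on $\eta=\Phi(\varepsilon^{V'}_{S',T})$.
So $\eta\in\cO^\times_{K,S',T}$. By \cite[Prop.~5.2]{Ru96}, the divisor of $\eta$
outside $S$ is $\pm\Phi(\varepsilon^V_{S,T})\cdot w$. Hence
$\Phi(\varepsilon^V_{S,T})$ kills the class of $w$ in $\Cl_{K,S,T}$.

If $|S\setminus V|\ge2$, then $e_\chi\eta=0$ for every $\chi$ that is split at
some place of $S\setminus V$. So $\eta$ is a unit at the finite places above
$S\setminus V$, and the class of $w$ is killed already in
$\Cl_{K,V\cup S_\infty,T}$. This completes the proof of Theorem \ref{main}. \qed

\section{The proof of Theorem \ref{second}}

By Lemma \ref{lambda} only the prime $2$ needs attention. In case (i), let
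$\Sigma$ consist of the given place. Then $X_{K,\Sigma}=0$, so Theorem \ref{core}
gives $\lambda_K\in\Lambda$. The ring $\Lambda$ is local and the augmentation of
$\lambda_K$ is a unit. Hence $\lambda_K\in\Lambda^\times$, as required.

Now let $K/k$ be biquadratic. Suppose first that $L_S(\chi,s)$ vanishes to order
exactly $r$ for every $\chi$. Then $S\setminus V$ is a single place with
decomposition group $G$, and (i) applies.

Otherwise we use the argument of \cite[\S\,3.3]{BM23}. Some idempotent
$e_{\chi_0}$ kills both sides of \eqref{bks}. An element $\sum_\chi a_\chi e_\chi$
with all $a_\chi\in\Z_2^\times$ lies in $\Lambda^\times$ if and only if
$\prod_\chi a_\chi\equiv1\pmod4$. So $\lambda_K$ becomes a unit of $\Lambda$ after
possibly changing the sign of its $\chi_0$-component. This change does not affect
the equality in Lemma \ref{lambda}, and \eqref{bks} follows. \qed

\end{document}
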